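# The cabling conjecture holds up to homology cobordism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gordon and Luecke proved that a reducible surgery on a nontrivial knot in $S^3$ has a lens space summand. We show that this summand is always the one predicted by the cabling conjecture: if $S^3_n(K)$ is reducible, then $n=pq$ and $S^3_n(K)\cong S^3_{p/q}(U)\,\#\,Y$. Moreover, there is a ribbon homology cobordism from $S^3_n(K)$ to the cabling surgery on a $(p,q)$-cable. As applications, we identify both lens spaces in any surgery with three summands, and we complete Lidman and Sivek's description of reducible Legendrian surgeries. We also prove the cabling conjecture for positive knots of genus $g$ whenever $2g-1$ is a prime power.

## 1. Introduction

Let $U$ be the unknot, and let $C_{p,q}(J)$ be the cable of a knot $J$ that winds $p\ge 2$ times longitudinally. There is an orientation-preserving diffeomorphism
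$$S^3_{pq}(C_{p,q}(J))\cong S^3_{p/q}(U)\,\#\,S^3_{q/p}(J),\tag{1}$$
and the dual knot of this surgery is the connected sum of the two dual knots on the right [Go1]. Here the *dual knot* is the core of the surgery solid torus. The cabling conjecture of González-Acuña and Short [GS] asserts that cabling surgeries are the only reducible surgeries on nontrivial knots in $S^3$.

### Previous results

Suppose a surgery on a nontrivial knot $K$ is reducible.

* The slope is a nonzero integer $n$ [Ga, GL1], and some summand is a lens space [GL2].
* At most one prime summand is not a lens space [VS]. There are at most three prime summands, and if there are three, one is a homology sphere [How].
* If $K$ is not a cable, then $|n|\le 2g(K)-1$ [MS].

The conjecture is known for many classes of knots. These include torus and satellite knots [Mo, Sc], knots of bridge number at most five [Gro], and Floer-thin knots [BD]. Greene [Gre] proved it whenever the surgery is a connected sum of lens spaces.

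For a general knot, the lens space summand has not been identified. Bodish and DeYeso [BD] showed that it is $S^3_n(U)$ when $K$ is slice. Lidman and Sivek [LS] reached the same conclusion when $n$ is sufficiently far below the maximal Thurston–Bennequin number $\overline{tb}(K)$. Their result leaves open a range of Legendrian slopes, as well as an exceptional summand $S^3_{-7/4}(U)$. They also showed that a reducing slope of a non-cabled positive knot equals $2g-1$, and they proved the conjecture for positive knots of genus two.

### New results

Our main theorem applies to every nontrivial knot. A cobordism is *ribbon* if it is built with only 1- and 2-handles. Homology has integer coefficients.

**Theorem 1.** *Let $K\subset S^3$ be a nontrivial knot such that $S^3_n(K)$ is reducible. Then there are coprime integers $p\geq2$ and $q$ with $n=pq$, a closed 3-manifold $Y$, and a knot $J\subset S^3$ with the following properties.*

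*(a) There is an orientation-preserving diffeomorphism*
$$S^3_n(K)\cong S^3_{p/q}(U)\,\#\,Y.$$
*The meridian of $K$ projects to the class of the dual knot in $H_1(S^3_{p/q}(U))$.*

*(b) There is a homology cobordism from $Y$ to $S^3_{q/p}(J)$ built with one 1-handle and one 2-handle.*

*(c) There is a ribbon homology cobordism from $S^3_n(K)$ to $S^3_n(C_{p,q}(J))$ in which the meridians of $K$ and $C_{p,q}(J)$ are homologous.*

*If $S^3_n(K)$ is not a connected sum of lens spaces, then any one of its lens space summands may be taken as the first summand in (a).*

This does not prove the cabling conjecture itself, since we do not show that $K$ is a cable.

No argument that uses only the homology cobordism class of $S^3$ can prove part (a). To see this, let $Z\neq S^3$ bound a contractible manifold. A left-handed trefoil in a ball in $Z$ has $(-7)$-surgery $S^3_{-7/4}(U)\# Z$, whereas (a) permits only $S^3_{-7}(U)$.

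**Corollary 2.** *If $S^3_n(K)$ has three prime summands, then $n=pq$ and $S^3_n(K)\cong S^3_{pq}(T_{p,q})\,\#\,Z$ for a torus knot $T_{p,q}$ and a homology sphere $Z$.*

**Corollary 3.** *If $n<\overline{tb}(K)$ and $S^3_n(K)$ is reducible, then $S^3_n(K)\cong S^3_n(U)\# Y$. The trace of the surgery is the boundary sum of a contractible Stein manifold and the disc bundle over $S^2$ with Euler number $n$.*

This removes both remaining alternatives in [LS, Theorem 1.11]. Such surgeries do exist, by Yasui [Ya].

**Corollary 4.** *In the notation of Theorem 1:*

*(i) The Tristram–Levine signatures satisfy $\sigma_K(\omega)=\sigma_{T_{p,q}}(\omega)$ whenever $\omega^p=1$. In particular, if $|n|$ is a prime power, then $\sigma_K$ vanishes at every $n$-th root of unity.*

*(ii) If $n>0$, the knot Floer invariants satisfy $V_i(K)=V_i(C_{p,q}(J))$ for $0\le i\le n/2$.*

**Corollary 5.** *No surgery on a nontrivial positive knot is the connected sum of a lens space and a nontrivial homology sphere. The cabling conjecture holds for positive knots of genus $g$ whenever $2g-1$ is a prime power, and for all positive knots of genus at most seven.*

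### Method and credit

We start from a great web of Gordon and Luecke. Section 3 shows that the web defines a nearly regular bipartite graph on a reducing sphere. For a sphere that is minimal among all reducing spheres, this follows from Hoffman's theorem [Hof]. We need it for a sphere that is minimal only among those separating two chosen summands, a variant noted by Zufelt [Zu]. We give a complete proof, whose last step adapts the "seemly pair" argument of Lee, Oh and Teragaito [LOT].

Section 4 uses an edge count due to Zufelt [Zu, Proposition 3.1], who applied it to the number of vertices of the web. The new observation is that this count forces the dual knot to be homologous, in the lens space summand, to the core of a Heegaard solid torus. Section 5 takes the other core as the companion $J$ and constructs the cobordism.

## 2. Minimal spheres and Scharlemann faces

Write $M$ for the exterior of $K$. Put $N=S^3_n(K)$, and let $K^*\subset N$ be the dual knot. Since $H_1(N)$ is finite, every sphere in $N$ separates. Since $n$ is an integer, $K^*$ is isotopic to the meridian $\mu_K$.

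If $N$ is a connected sum of lens spaces, then $K$ is a cable and $n$ is its cabling slope [Gre]. Theorem 1 then follows from (1), using a product cobordism with a cancelling pair of handles.

From now on, assume that $N$ has a prime summand $B$ that is not a lens space. The other prime summands are lens spaces [GL2, VS], and their orders are pairwise coprime because $H_1(N)$ is cyclic. Thus the prime summands are pairwise non-homeomorphic. Fix any lens space summand $A$, and put $p=|H_1(A)|$.

Call a sphere in $N$ *admissible* if $A$ and $B$ are summands of opposite sides. This is well defined by uniqueness of prime decompositions. We will use the following observation.

> **(∗)** Suppose $S$ is admissible and $T$ is a disc with $T\cap S=\partial T$. If $\partial T$ divides $S$ into discs $E$ and $E'$, then one of $T\cup E$ and $T\cup E'$ is admissible.

Indeed, $T$ cuts one side of $S$ into two pieces. One piece contains whichever of $A,B$ lies on that side, and its boundary is admissible.

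Choose an admissible sphere $S$ that meets the surgery solid torus in the least possible number $m$ of meridian discs. The number $m$ is even, and it is positive because $M$ is irreducible. Label the discs $u_i$, for $i\in\mathbb Z/m$, in order along $K^*$. Let $H_i$ be the part of the solid torus between $u_i$ and $u_{i+1}$. These 1-handles lie alternately on the two sides of $S$.

The planar surface $P=S\cap M$ is incompressible, by (∗) and minimality. It is not a boundary-parallel annulus, so it is also boundary-incompressible.

### The great web

Consider a sphere $\widehat Q\subset S^3$ meeting a neighbourhood of $K$ in meridian discs, with $Q=\widehat Q\cap M$ transverse to $P$. Assume that each component of $\partial Q$ meets each component of $\partial P$ once.

The meridian discs and the arcs of $P\cap Q$ are the vertices and edges of a graph in $\widehat Q$. An edge-end has *label* $i$ if it lies on $\partial u_i$. Each label occurs once at each vertex, in cyclic order. Two vertices are *parallel* if their labels increase in the same rotational direction.

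We use the following theorem, which combines Gabai's thin position [Ga] with the main combinatorial result of [GL2]. See [Go2, Theorem 6.1].

**Theorem 6 (Gordon–Luecke).** *One can choose $\widehat Q$ so that no arc of $P\cap Q$ is boundary-parallel in either surface, and so that there is a disc $D\subset\widehat Q$ with the following properties.*

1. *The disc $D$ contains $v\ge1$ vertices, all parallel.*
2. *At most $m-2$ edge-ends at these vertices belong to edges that are not contained in $D$.*

Call the exceptional edge-ends *ghosts*. Let $\Lambda$ be the graph formed by the vertices and edges contained in $D$. Since $P$ is incompressible and $M$ is irreducible, we may remove all circles of $P\cap Q$ that bound discs in $Q$, without changing the arcs. Every disc face then has interior disjoint from $S$.

The vertices in $D$ are parallel, so we can orient $D$ such that face boundaries traverse each corner from a label $i$ to the label $i+1$. Call this an *$i$-corner*. It runs along $H_i$.

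A side of an edge of $\Lambda$, traversed from label $y$ to label $z$, leads from a $(y-1)$-corner to a $z$-corner. These corners lie on the same side of $S$. This gives the *parity rule*: the two labels of an edge of $\Lambda$ have opposite parity.

### Scharlemann faces

A *Scharlemann face* is a disc face in $D$ all of whose corners are $i$-corners for a single $i$. It has at least two edges, since no arc is boundary-parallel.

On $S$, its edges join $u_i$ to $u_{i+1}$ and cut $S\setminus(u_i\cup u_{i+1})$ into discs. We call these discs its *regions*. For a region $R$, let $|R|$ be the number of discs $u_j$ in $R$.

**Lemma 7.** *Let $f$ be a Scharlemann face with $i$-corners.*

1. *A regular neighbourhood $W$ of $S\cup H_i\cup f$ is a twice-punctured copy of $A$, and $f$ has $p$ edges.*
2. *Every region $R$ of $f$ satisfies $|R|\le (m-2)/2$.*
3. *Every Scharlemann face has $i$-corners, for this same $i$.*

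*Proof.* (1) Let $\ell\geq2$ be the number of edges of $f$. A neighbourhood of $S\cup H_i$ is a punctured solid torus, and $\partial f$ runs over $H_i$ exactly $\ell$ times, always in the same direction. So $W$ is a twice-punctured lens space of order $\ell$.

One boundary sphere of $W$ is parallel to $S$. The other meets $K^*$ in $m-2$ points, so it is not admissible. The lens space between these spheres must therefore be $A$ or $B$. Hence it is $A$, and $\ell=p$. In particular, $H_i$ lies on the side of $S$ containing $A$.

(2) Remove from $S$ an open subdisc of $R$ containing all the $u_j$ in $R$, and call the remaining disc $E$. A regular neighbourhood of $E\cup H_i\cup f$ is a once-punctured copy of $A$. Its boundary is admissible and meets $K^*$ in $2+2(m-2-|R|)$ points. This number is at least $m$, which gives the bound.

(3) Suppose $f'$ is a Scharlemann face with $j$-corners, where $j\ne i$. By the proof of (1), $H_i$ and $H_j$ lie on the same side of $S$. So $\{i,i+1\}$ and $\{j,j+1\}$ are disjoint.

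The discs $u_j,u_{j+1}$ and the edges of $f'$ thus lie in a single region $R$ of $f$. The connected set $S\setminus R$ then lies in a single region of $f'$. By (2) for $f$, this set contains at least $2+(m-2)/2$ of the discs $u_k$. That contradicts (2) for $f'$. ∎

## 3. The labels of the ghosts

Suppose no ghost has label $x$. Starting at any vertex of $\Lambda$, repeatedly leave along the edge-end labelled $x$. This eventually traces an embedded cycle, called an *$x$-cycle*.

Choose an innermost $x$-cycle, bounding a disc $\Delta\subset D$. The graph $\Lambda\cap\Delta$ is connected, because the same walk from any interior vertex must reach $\partial\Delta$. Thus all faces in $\Delta$ are discs.

Order $\mathbb Z/m$ by
$$x\prec x+1\prec\cdots\prec x-1 .$$
Call a side of an edge a *rise* if it leads from an $i$-corner to a $j$-corner with $i\prec j$. Let $\rho(f)$ be the number of rises in the boundary of a face $f$. Then $\rho(f)=0$ exactly when $f$ is a Scharlemann face.

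**Lemma 8.** $\displaystyle\sum_{f\subset\Delta}\bigl(1-\rho(f)\bigr)=1.$

*Proof.* A side traversed from label $y$ to label $z$ is a rise exactly when $y-1\prec z$. This fails if $y=x$ or $z=x$. Otherwise it is equivalent to $y\prec z$, since $y\neq z$. The two sides of an edge are traversed in opposite directions. So an edge with a label $x$ contributes no rise, and every other edge contributes exactly one.

Let $V,E,F$ count the vertices, edges and faces in $\Delta$. Exactly $V$ of the edges have a label $x$, and these include all edges of $\partial\Delta$. Hence $\sum\rho(f)=E-V=F-1$. ∎

There are fewer ghosts than labels, so Lemma 8 applies to some label. It shows that a Scharlemann face exists. By Lemma 7, we may shift the labels so that **every Scharlemann face has 1-corners**.

**Proposition 9.** *Every label $x\notin\{1,2\}$ is the label of a ghost.*

*Proof.* Suppose some such $x$ is not. Then $m\ge4$. Take $\Delta$, $\prec$ and $\rho$ as above. The labels $0\prec1\prec2$ are consecutive in this order.

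**Step 1: faces with only two kinds of corner.** An edge of a Scharlemann face has labels $1$ and $2$, so it does not lie in $\partial\Delta$. Its other side leads from a 0-corner to a 2-corner, and is a rise.

Form a graph whose vertices are the faces in $\Delta$, with one edge dual to each edge of a Scharlemann face. By Lemma 8, some component has $\sum(1-\rho)\ge1$. Let this component contain $s$ Scharlemann faces and $t$ other faces. Necessarily $s\geq1$.

The component is connected and has $sp$ edges, each accounting for a rise. Therefore
$$1\le s+t-\sum\rho\le s+t-sp\le1 ,$$
where the sum is over the component. Equality holds throughout.

Call the $t$ other faces *neighbours*, and call the $sp$ edges of the Scharlemann faces *special*. We have shown that
$$t=s(p-1)+1,\tag{2}$$
and that every rise of a neighbour occurs along a special edge. Each special edge belongs to exactly one neighbour, and each neighbour has at least one special edge.

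Between successive rises of a neighbour, its corner indices decrease weakly from $2$ to $0$ and remain even. So a neighbour has only 0-corners and 2-corners, and it has both kinds. It follows that:

* its edges with labels $1,2$ are exactly its special edges;
* each of its other edges has an end on $u_0$ or $u_3$;
* at least one of its edges joins $u_0$ to $u_3$.

**Step 2: two neighbours in one region.** The special edges cut $S\setminus(u_1\cup u_2)$ into $sp$ discs. By Step 1, one of these discs, say $G$, contains $u_0$, $u_3$ and every non-special edge of every neighbour. Number the special edges $e_k$, for $k\in\mathbb Z/sp$, in cyclic order, with $G$ between $e_0$ and $e_1$.

The boundaries of the $s$ Scharlemann faces are disjoint essential curves on the torus obtained by tubing $S$ along $H_1$. They are therefore parallel, and $\partial u_1$ crosses each of them always in the same direction. Thus the Scharlemann face containing $e_k$ has edges $e_{k+js}$, for $j\in\mathbb Z/p$. For $1\le k\le s$, let $R_k$ be its region containing $G$. This region lies between $e_{k-s}$ and $e_k$.

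Consider the $2s$ edges $e_{1-s},\dots,e_s$. At most $s(p-2)$ neighbours have a special edge outside this list. By (2), at least $s+1$ neighbours have all their special edges in the list. So one of these neighbours has exactly one special edge.

After reversing the numbering by $k\mapsto1-k$ if necessary, we may assume this edge has index in $\{1,\dots,s\}$. Choose the least $k\in\{1,\dots,s\}$ such that the neighbour $g$ containing $e_k$ has no other special edge.

The closure of $R_k$ contains $s+1$ special edges, leaving $s(p-1)-1$ outside it. By (2), at least two neighbours have all their edges in this closure. One is $g$. Call another $g'$.

**Step 3: the two boundaries are not parallel.** Let $E\subset S$ be a small disc neighbourhood of $u_1\cup u_2\cup\overline{R_k}$. Tube $E$ along $H_0$ and $H_2$ to obtain a genus two surface $T_0$ with boundary $\partial E$.

The curves $\partial g$ and $\partial g'$ lie disjointly on $T_0$. Each of them crosses each of the circles $\partial u_0,\dots,\partial u_3$ at least once, always in the same direction. In particular, both curves are nonseparating.

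Suppose they cobound an annulus in $T_0$. Because the crossings have constant direction, the four circles meet this annulus in spanning arcs and cut it into rectangles. These rectangles match the edges of $g$ with edges of $g'$ having the same labels. So $g'$ has exactly one special edge $e_l$.

The rectangle between $e_k$ and $e_l$ is the strip between them in $\overline{R_k}$. It contains neither $u_0$ nor $u_3$, so it does not contain $G$. Hence $1\le l<k$, contradicting the choice of $k$.

**Step 4: a smaller admissible sphere.** Push the interior of $T_0$ slightly into the side of $S$ containing $H_0$ and $H_2$, and compress it along $g$ and $g'$. Let $T$ be the resulting component with boundary $\partial E$.

We claim that $T$ is a disc. This is clear if $\partial g\cup\partial g'$ does not separate $T_0$. If it does separate, the genera of the two pieces sum to one. By Step 3, the piece not containing $\partial E$ is not an annulus, so it has genus one. The other piece is therefore planar, and $T$ is again a disc.

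Put $r=|R_k|$. The disc $E$ meets $K^*$ in $r+2$ points. Tubing removed four of them, so $T$ meets $K^*$ in at most $r-2$ points. Using Lemma 7(2), we get
$$|(T\cup E)\cap K^*|\le 2r\le m-2,\qquad |(T\cup (S\setminus E))\cap K^*|\le m-4 .$$
By (∗), one of these two spheres is admissible. This contradicts the minimality of $m$. ∎

## 4. The homology class of the dual knot

There are at most $m-2$ ghosts. By Proposition 9, there is exactly one with each label outside $\{1,2\}$, and none with label $1$ or $2$.

Let $\Gamma\subset S$ be the graph whose vertices are the discs $u_i$ and whose edges are those of $\Lambda$. By the parity rule, each edge joins an odd-indexed vertex to an even-indexed vertex. The vertices $u_1$ and $u_2$ have valence $v$. All other vertices have valence $v-1$.

Fix a Scharlemann face $f$. Its corners lie at distinct vertices of $\Lambda$, so $v\ge p\ge2$. The next lemma is the count from [Zu].

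**Lemma 10.** *Each region of $f$ contains equally many odd- and even-indexed discs $u_j$.*

*Proof.* Suppose a region contains $a$ odd-indexed and $b$ even-indexed discs. Let $n_1$ and $n_2$ count the edge-ends of $\Gamma$ at $u_1$ and $u_2$ that point into the region. Counting the edges inside the region by their odd ends and by their even ends gives
$$n_1+(v-1)a=n_2+(v-1)b.$$
The edges of $f$ use $p$ edge-ends at each of $u_1$ and $u_2$. So $0\le n_1,n_2\le v-p<v-1$, and therefore $a=b$. ∎

Let $W$ be the twice-punctured copy of $A$ from Lemma 7. Write $A=W\cup\mathbb B_0\cup\mathbb B_1$, where the $\mathbb B_i$ are balls and $\partial\mathbb B_0$ is the boundary component parallel to $S$. The union of $\mathbb B_0$ with a neighbourhood of $S\cup H_1$ is a Heegaard solid torus $V$ of $A$.

Let $\pi\colon N\to A$ be the identity on $W$, and send the two components of $N\setminus W$ into the corresponding balls. If $Y$ is the connected sum of the prime summands other than $A$, then $\pi_*$ is the projection
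$$H_1(N)=H_1(A)\oplus H_1(Y)\longrightarrow H_1(A).$$

**Proposition 11.** *The class $\pi_*[K^*]$ is represented by the core of $V$.*

*Proof.* The intersection $K^*\cap W$ consists of the following arcs.

* One arc $\alpha$ runs through $H_1$ and has both ends on $\partial\mathbb B_0$.
* For each $j\ne1,2$, a short arc $\beta_j$ crosses $S$ at $u_j$ and joins the two boundary spheres of $W$. It runs from $\mathbb B_0$ to $\mathbb B_1$ when $j$ is odd, and in the opposite direction when $j$ is even.

Suppose $u_j$ and $u_k$ lie in the same region of $f$ and have indices of opposite parity. Take a path joining them in that region. Its product with the collar interval is a rectangle in $W$, with two sides $\beta_j,\beta_k$ and the other two sides on $\partial W$. Hence
$$[\beta_j]+[\beta_k]=0\quad\text{in }H_1(A,\mathbb B_0\cup\mathbb B_1).$$

By Lemma 10, all the $\beta_j$ cancel in this way. So $\pi_*[K^*]$ has image $[\alpha]$ in this relative group, into which $H_1(A)$ injects. Closing $\alpha$ by an arc in $\mathbb B_0$ gives the core of $V$. ∎

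## 5. Proof of Theorem 1

### The companion

Let $J$ be a core of the Heegaard solid torus complementary to $V$. Choose it inside $W$ and disjoint from $K^*$. Identify $V$ with $A\setminus\nu(J)$, where $\nu$ denotes an open tubular neighbourhood. Then
$$N\setminus\nu(J)=V\,\#\,Y .$$
Let $w\colon H_1(N\setminus\nu(J))\to H_1(V)=\mathbb Z$ be the projection. The meridian of $J$ maps to $\pm p$. By Proposition 11, we can choose the generator of $H_1(V)$ so that $w(K^*)\equiv1\pmod p$.

Isotoping $J$ within $W$ once across $K^*$ changes the class of $K^*$ by a meridian of $J$, with either desired sign. So we may arrange that
$$w(K^*)=1 .$$
After shrinking the surgery solid torus, $J$ lies in $M$. We now regard $K\cup J$ as a link in $S^3$.

### Part (a)

Use standard meridians and longitudes in $S^3$. Orient the link so that $w(\mu_K)=1$ and $w(\mu_J)=-p$, and put $q=\operatorname{lk}(K,J)$. In the homology of the link exterior, $\lambda_K=q\mu_J$ and $\lambda_J=q\mu_K$. The curve $n\mu_K+\lambda_K$ bounds a disc in $N\setminus\nu(J)$. Hence
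$$0=w(n\mu_K+\lambda_K)=n-pq,\qquad w(\lambda_J)=q .$$

Thus $n=pq$. The restriction of $w$ to $H_1(\partial V)$ is surjective, so $p$ and $q$ are coprime. Its kernel is generated by the meridian of $V$, which is therefore
$$q\mu_J+p\lambda_J.\tag{3}$$

Identify $\overline{\nu(J)}$, preserving orientation, with the exterior of an unknot $U$, so that $\mu_U=\lambda_J$ and $\lambda_U=\mu_J$. The curve (3) becomes $p\mu_U+q\lambda_U$. Hence
$$A=\overline{\nu(J)}\cup V\cong S^3_{p/q}(U),$$
with $V$ as the surgery solid torus. Together with Proposition 11, this proves (a).

### Part (b)

Perform $n$-surgery on $K$ and $q/p$-surgery on $J$. By (3), this glues to $V\#Y$ a solid torus with the same meridian as $V$. The result is
$$(S^1\times S^2)\,\#\,Y .$$
In this manifold, $K^*$ crosses the nonseparating sphere algebraically once, because $w(K^*)=1$.

Attach a 1-handle to $Y\times[0,1]$, so that the upper boundary is this manifold. Then attach a 2-handle along $K^*$ with framing $\mu_K$. This undoes the surgery on $K$, so the new upper boundary is $S^3_{q/p}(J)$. Call the resulting cobordism $X$.

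The two handles cancel algebraically, so $H_*(X,Y)=0$. By duality, $X$ is a homology cobordism. This proves (b).

### Part (c)

Take a ball in $Y$ disjoint from the attaching regions of the handles. Use it to form the levelwise connected sum of $X$ with $A\times[0,1]$. By (1), this is a ribbon homology cobordism from $N$ to $S^3_n(C_{p,q}(J))$.

It remains to compare meridians. Write $[K^*]=(1,y)\in H_1(V)\oplus H_1(Y)$. In $S^1\times S^2$, the core of $V$ is isotopic to the core $J^*$ of the $q/p$-surgery solid torus. Since $K^*$ bounds a disc in $X$, we have $y=\pm[J^*]$ in $H_1(X)$.

Thus, up to a sign in each summand, $\mu_K$ is homologous to the sum of the two dual knots in (1). Every lens space has an orientation-preserving diffeomorphism acting by $-1$ on first homology. Using this diffeomorphism and a choice of orientation of the cable, we can match both signs. This proves (c).

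The lens space summand $A$ was arbitrary, which proves the last assertion of the theorem. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 2.** By [VS, How], we have $N=A_1\#A_2\#Z$, where the $A_i$ are lens spaces and $Z$ is a nontrivial homology sphere. Put $p=|H_1(A_1)|$ and $q=n/p$, so that $|H_1(A_2)|=|q|$. Applying Theorem 1 to each lens space gives
$$A_1\cong S^3_{p/q}(U),\qquad A_2\cong S^3_{q/p}(U).$$
By (1), their connected sum is $S^3_{pq}(T_{p,q})$. ∎

**Proof of Corollary 3.** By [LS, Proposition 1.4 and Theorem 1.6], we have $n<-1$ and $\overline{tb}(K)<0$, and $N$ is the sum of a lens space of order $|n|$ and an irreducible homology sphere. So $p=|n|$ and $q=-1$ in Theorem 1, and the lens space is $S^3_n(U)$. We are therefore in case (1) of [LS, Theorem 1.11], which gives the stated description of the trace. ∎

**Proof of Corollary 4.** (i) Let $\omega\ne1$ satisfy $\omega^p=1$. Let $\chi$ be the character of $H_1(N)$ sending $\mu_K$ to $\omega$. The Casson–Gordon signature satisfies
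$$\sigma(N,\chi)=\sigma_K(\omega)+c(n,\omega),$$
where $c(n,\omega)$ does not depend on $K$; see [CG, Lemma 3.1] and [Gi, Theorem 3.6]. This signature is additive under connected sum and vanishes for the trivial character.

Since $|H_1(Y)|=|q|$ is coprime to $p$, the character $\chi$ is trivial on $Y$. By Theorem 1(a), $\sigma(N,\chi)$ is therefore the signature of $S^3_{p/q}(U)$ with the character sending its dual knot to $\omega$. By (1), the same computation applies to $T_{p,q}$. Hence $\sigma_K(\omega)=\sigma_{T_{p,q}}(\omega)$.

If $|n|$ is a prime power, then $p=|n|$ and $q=\pm1$, so $T_{p,q}$ is the unknot.

(ii) With the standard labelling of $\mathrm{Spin}^c$ structures by $\mathbb Z/n$, the formula of [NW, Proposition 1.6] reads
$$d(S^3_n(K),i)=\delta(i)-2V_{\min(i,n-i)}(K),\qquad \delta(i)=\frac{(2i-n)^2-n}{4n},$$
for $0\le i\le n$.

The cobordism in Theorem 1(c) preserves $d$-invariants. Its identification of $\mathrm{Spin}^c$ structures respects conjugation and the action of the meridians. It thus has the form $i\mapsto\pm i+c$, where $2c\equiv0\pmod n$.

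If $c=n/2$, then both
$$\delta(0)-\delta(n/2)=\frac n4\qquad\text{and}\qquad\delta(1)-\delta(n/2\pm1)=\frac n4-1$$
would be even integers, which is impossible. So $c=0$, and the formula gives the claim. ∎

**Proof of Corollary 5.** A nontrivial positive knot can be turned into the right-handed trefoil by changing positive crossings to negative ones [CoG, PT]. Such a change does not decrease any Tristram–Levine signature. Therefore
$$\sigma_K(\omega)\le\sigma_{T_{2,3}}(\omega)=-2\qquad\text{whenever }|\omega|=1\text{ and }\operatorname{Re}\omega\le0 .$$

Suppose a surgery on $K$ is the sum of a lens space and a nontrivial homology sphere. Then $q=\pm1$ in Theorem 1. By Corollary 4(i), $\sigma_K$ vanishes at every $p$-th root of unity. Since $p\ge2$, one of these roots has nonpositive real part. This is a contradiction, and proves the first assertion.

The cabling conjecture holds for cables [Mo, Sc]. So suppose $K$ is positive, is not a cable, and has a reducible surgery. By [LS, Theorem 1.7], the slope is $n=2g-1$. By Theorem 1 and the preceding paragraph, $2g-1=pq$ for coprime integers $p,q>1$. Hence $2g-1$ is not a prime power. Since it is odd, it is at least $15$, and so $g\ge8$. ∎
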